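\documentclass[12pt,twoside]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Cp}{\CC_p}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calO}{{\mathcal O}}
\newcommand{\Ohat}{\widehat{\calO}}
\newcommand{\BdR}{\mathbb{B}_{\rm dR}^{+}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
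\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{thmblank}{Theorem}

\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem*{remarks}{Remarks}
\newtheorem{example}[thm]{Example}

\numberwithin{equation}{section}

\title[Non-archimedean curves on surfaces]{McQuillan's degeneracy theorem
for $p$-adic analytic curves on surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-archimedean analytic curve tangent to an algebraic
foliation on a surface of general type lies in a rational or elliptic
curve. The field has characteristic zero and any residue characteristic.
The non-archimedean Green--Griffiths--Lang conjecture follows for surfaces
of general type with big cotangent bundle, in particular when
$c_1^2>c_2$, and for generic surfaces of degree at least $21$ in $\PP^3$.
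In place of Ahlfors currents, the proof uses the classification of
foliations, $p$-adic Hodge theory, and Hecke correspondences.
\end{abstract}

\maketitle

Ahlfors' theory of covering surfaces \cite{Ah} rests on the principle that
the image of a large disk under a meromorphic function has little boundary
compared with its area. In one dimension that principle leads to the Five
Islands Theorem. In higher dimension it attaches a closed positive current
to every entire curve, and McQuillan \cite{McQ1} used those currents to
prove the following case of the Green--Griffiths--Lang conjecture.

\begin{thmblank}
{\rm (McQuillan's Complex Degeneracy Theorem)}
Let $X$ be a complex projective surface of general type. No holomorphic map
$\CC\to X$ tangent to an algebraic foliation has Zariski dense image.
\end{thmblank}

Together with work of Bogomolov \cite{Bog}, this shows that on a surface of
general type with $c_1^2>c_2$, all entire curves lie in finitely many
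rational and elliptic curves. Demailly and El Goul \cite{DE} deduced that
very general surfaces of degree at least $21$ in $\PP^3$ are hyperbolic.
The complex conjecture has very recently been announced for all surfaces;
see \cite{Ent,GHX}.

We will study the same questions over non-archimedean fields, with the
following notation.
\begin{tabbing}
\hspace{0.4in} \= $K$ \hspace{0.45in} \=
  an algebraically closed field of characteristic zero, complete \\
\> \> for a non-trivial non-archimedean absolute value $|\cdot|$ \\
\> $p$ \> the residue characteristic of $K$, possibly zero \\
\> $\Gm$ \> the analytic multiplicative group over $K$, with coordinate $z$
\end{tabbing}
The main case to keep in mind is $K=\Cp$. An \emph{analytic curve} in a
variety $X$ is an analytic map $f:\Gm\to X$. Every entire curve
$\Aff^1\to X$ restricts to one, but not conversely, since there is no
non-archimedean exponential covering $\Aff^1\to\Gm$.

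Berkovich \cite{Berk1} proved the analogue of Picard's theorem for curves,
and Cherry \cite{Che} treated subvarieties of abelian varieties.
Javanpeykar and Vezzani \cite{JV} then formulated the non-archimedean
Green--Griffiths--Lang conjecture. It says that if every map from an
abelian variety to a proper variety $X$ is constant, then $X$ is
\emph{$K$-analytically Brody hyperbolic}, meaning that every analytic map
from a connected algebraic group to $X$ is constant. They proved it when
the hypothesis holds for a special fiber of $X$. Morrow \cite{Mor} proved
it for surfaces dominating an elliptic curve. These results do not apply
to a regular surface whose reductions contain rational curves.

Benedetto \cite{Ben} proposed developing a non-archimedean theory of
covering surfaces, and he proved a Four Islands Theorem as a first step.
His examples show that for $p>0$, such a theorem needs hypotheses on the
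boundary length that have no complex counterpart. The use of Stokes'
theorem in McQuillan's proof also fails to carry over, as
Example~\ref{ex:theta} shows. Nevertheless, the degeneracy theorem holds
with no extra hypothesis.

\begin{mthm}
{\rm (Non-archimedean Degeneracy Theorem)}
Let $X$ be a smooth projective surface of general type over $K$, and let
$f:\Gm\to X$ be a nonconstant analytic curve. Suppose that the tangent
directions of $f$ lie in a proper algebraic subset of $\PP(T_X)$; for
example, suppose that $f$ is tangent to an algebraic foliation. Then the
image of $f$ lies in a curve of geometric genus at most one.
\end{mthm}

It follows that on a surface of general type with big cotangent bundle,
finitely many rational and elliptic curves contain every nonconstant
analytic curve (Corollary~\ref{cor:big}). In particular, the conjecture of
Javanpeykar and Vezzani holds for such surfaces. It also follows that a
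generic surface of degree at least $21$ in $\PP^3$ is $K$-analytically
Brody hyperbolic (Corollary~\ref{cor:kob}). We do not prove the conjecture
for all surfaces, or in higher dimension.

The first half of the proof adapts McQuillan's refined tautological
inequality. Combined with the classification of foliations due to Brunella,
McQuillan and Mendes, it reduces the problem to Hilbert modular foliations.
Over $\CC$ one could stop there, because the leaves of those foliations are
covered by disks. Over $K$ they are the main difficulty. We show that a
Zariski dense leaf would itself be an affine algebraic curve, immersed
analytically. We exclude $\Aff^1$ and $\Gm$ by $p$-adic Hodge theory. Any
other affine curve would pass through a CM point, and would inherit from
that point more Hecke correspondences than an affine curve can have.

Section~\ref{sect:char} reviews characteristic functions, and
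Section~\ref{sect:fol} applies them to foliations. In
Section~\ref{sect:siegel} we study analytic families of abelian varieties
over $\Gm$. Section~\ref{sect:leaves} constructs the leaves of a foliation
as Berkovich curves, and Section~\ref{sect:hilb} treats Hilbert modular
foliations. The Main Theorem and its corollaries are proved in
Section~\ref{sect:thm}, and Section~\ref{sect:ex} gives examples.

\section{Characteristic functions}
\label{sect:char}

We use the same symbol for a variety and its analytification. For
$t\in\RR$, let $|\cdot|_t$ be the Gauss norm of radius $e^t$, which is an
absolute value on the field of meromorphic functions on $\Gm$. Write
$D=z\,d/dz$. Inspection of Laurent series gives
\begin{equation}
\label{eq:logder}
|Dg|_t\leq |g|_t
\end{equation}
for analytic $g$, and hence for meromorphic $g$. For $a\in K^\times$ and
$t\geq0$, put $w_a(t)=\max\{0,\,t-|\log|a||\}$. Jensen's formula says that
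for $g\neq 0$,
$$\sum_a \ord_a(g)\,w_a(t)=\log|g|_t+\log|g|_{-t}-2\log|g|_0 .$$

Let $X$ be a projective variety. We metrize a very ample line bundle on $X$
by $\|s\|=|s|/\max_i|s_i|$, where $\{s_i\}$ is a basis of sections. Other
line bundles are metrized as quotients of very ample ones. These metrics
make sense at points over any valued extension of $K$. Any two of them
differ by a bounded factor, and global sections have bounded norm.
An analytic curve $f:\Gm\to X$ is a point of $X$ over the field of
meromorphic functions, so it gives norms $\|\cdot\|_t$ on meromorphic
sections of $f^*L$. Conversely, every such point is an analytic curve,
because meromorphic maps from smooth curves to projective varieties are
analytic.

\begin{defin}
Let $\sigma\neq0$ be a meromorphic section of $f^*L$. The
\emph{characteristic function} of $f$ with respect to $L$ is
$$T_L(t)=\sum_a\ord_a(\sigma)\,w_a(t)-\log\|\sigma\|_t-\log\|\sigma\|_{-t},
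\qquad t\geq 0.$$
\end{defin}

Up to $O(1)$, this function is independent of $\sigma$ and of the metric,
additive in $L$, and functorial in $X$. If $f^*L$ has a nonzero analytic
section of bounded norm, then $T_L\geq -O(1)$. Two consequences will be
used often.
\begin{itemize}
\item If $A$ is ample and $f$ is nonconstant, then $T_A(t)\to\infty$. To
see this, use a section of a power of $A$ that vanishes at $f(1)$ but not
on the whole image.
\item If $f$ has Zariski dense image and $L$ is big, then
$T_A\leq mT_L+O(1)$ for some $m\geq1$, because $L^m\otimes A^{-1}$ has a
nonzero section for some $m$.
\end{itemize}

Now let $X\subseteq\PP^M$ be smooth. For each $t$ there is a standard
affine chart in which the coordinates of $f$ have norm at most $1$.
By \eqref{eq:logder}, the section $Df$ of $f^*T_X$ therefore satisfies
\begin{equation}
\label{eq:Dbound}
\|Df\|_t=O(1).
\end{equation}
For a subbundle $V\subseteq T_X$, let $\PP(V)$ be the bundle of lines in
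$V$. A nonconstant curve $f$ tangent to $V$ has a lift
$f':\Gm\to\PP(V)$ given by its tangent direction. The next lemma is the
non-archimedean form of the tautological inequality of \cite{McQ1}.

\begin{lemma}
\label{lem:taut}
The lift $f'$ satisfies $T_{\calO(1)}\leq O(1)$. In particular, $\calO(1)$
is not big on the Zariski closure of the image of $f'$.
\end{lemma}

{\bf Proof.}
By \eqref{eq:Dbound}, $Df$ is a nonzero analytic section of
$f'^*\calO(-1)$ of bounded norm. This gives the first statement, and the
two consequences above give the second.
\qed

When $X$ is a curve, $\calO(1)$ is its canonical bundle. Thus we recover
the fact that a nonconstant analytic curve whose Zariski closure is
one-dimensional lies in a curve of geometric genus at most one.

\section{Foliations on surfaces}
\label{sect:fol}

A \emph{foliation} $\calF$ on a smooth surface $X$ is a line bundle
$T_{\calF}$ with a map $T_\calF\to T_X$ that vanishes at finitely many
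points, the \emph{singularities}. We write $K_\calF=T_\calF^{-1}$. The
foliation is \emph{reduced} if at each singularity the linear part of a
generating vector field $v$ has eigenvalues $\lambda\neq0$ and $\lambda'$
with $\lambda'/\lambda\notin\QQ_{>0}$. By Seidenberg's theorem, every
foliation becomes reduced after finitely many blow-ups. We refer to
\cite{Bru} for this background.

At a reduced singularity there are formal coordinates $x,y$ such that
\begin{equation}
\label{eq:sep}
v(x)=ax,\qquad v(y)=by,\qquad a(0)=\lambda',\qquad b(0)=\lambda .
\end{equation}
Every formal arc through the singularity that is tangent to $\calF$ lies in
$\{xy=0\}$. Otherwise $\lambda'/\lambda$ would be the ratio of the orders
of $x$ and $y$ along the arc.

The following lemma is modeled on McQuillan's refined tautological
inequality.

\begin{lemma}
\label{lem:refined}
Let $\calF$ be a reduced foliation on a smooth projective surface $X$.
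Suppose that some analytic curve $f$ tangent to $\calF$ has Zariski dense
image. Then $K_\calF$ is not big.
\end{lemma}

{\bf Proof.}
Fix a very ample bundle $A$. It suffices to prove that
$T_{K_\calF}\leq\eps T_A+O(1)$ for every $\eps>0$. Write $Df$ as the image
of a meromorphic section $\tau$ of $f^*T_\calF$.

Let $r$ be the number of singularities. Each singularity $P$ has an affine
neighborhood $U$, containing no other singularity, on which $A$ is trivial
and $T_\calF$ has a generator $v$. Let $\mm\subseteq\calO(U)$ be the ideal
of $P$. Fix $\mu\geq1$ such that for every $P$, the ideal of the zero
scheme of $v$ contains $\mm^\mu$.

Fix $N\geq2$. Choose $x_N,y_N,b_N\in\calO(U)$ congruent modulo $\mm^N$ to
the series $x,y,b$ of \eqref{eq:sep}. Then
$$e=v(y_N)-b_Ny_N\in\mm^N .$$
The ideal $(x_Ny_N)+\mm^N$ has colength $2N-1$, while $h^0(A^k)>k^2/2$.
So for $k=\lceil 2\sqrt{rN}\,\rceil$ there is a nonzero section $s$ of
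$A^k$ that lies in this ideal at every singularity. Scale it so that
$\|s\|\leq1$. By density, $f^*s\neq0$. We claim that
\begin{equation}
\label{eq:local}
-\ord_a\tau\leq\frac{\mu}{N}\ord_a f^*s,
\qquad
\log\|\tau\|_t\leq-\frac{\mu}{N}\log\|f^*s\|_t+O(1)
\end{equation}
for all $a\in K^\times$ and $t\in\RR$.

If $f(a)$ is not a singularity, then $\ord_a\tau\geq0$. If $f(a)=P$, let
$n$ be the order of $f^*\mm$ at $a$. Then $\ord_a\tau\geq-\mu n$. The germ
of $f$ lies in $\{xy=0\}$, so $\ord_af^*s\geq Nn$. This proves the first
inequality.

For the second, embed each $U$ in affine space by functions $u_i$ vanishing
at $P$, and put $d_P=\min\{1,\max_i|u_i\circ f|_t\}$. Let $P$ be a
singularity for which $d=d_P$ is smallest. (If $r=0$, put $d=1$.) By
\eqref{eq:Dbound},
\begin{equation}
\label{eq:crude}
\log\|\tau\|_t\leq-\mu\log d+O(1).
\end{equation}
We may therefore assume that $d$ is less than a fixed small constant.
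Then $|b_N\circ f|_t=|\lambda|$ and $|e\circ f|_t\leq Cd^N$, with $C$
independent of $t$. Write $\tau=\tau_0v$.

If $|\lambda|\,|y_N\circ f|_t>Cd^N$, then
$|v(y_N)\circ f|_t=|\lambda|\,|y_N\circ f|_t$. Since
$D(y_N\circ f)=\tau_0\cdot v(y_N)\circ f$, inequality \eqref{eq:logder}
gives $|\tau_0|_t\leq|\lambda|^{-1}$, so that $\|\tau\|_t=O(1)$. In the
opposite case, $\|f^*s\|_t=O(d^N)$ by the choice of $s$, and we use
\eqref{eq:crude}. This proves the claim.

Summing \eqref{eq:local} gives $T_{K_\calF}\leq(\mu k/N)\,T_A+O(1)$.
Since $k/N\to0$ as $N\to\infty$, we are done.
\qed

Let $\HH$ be the complex upper half-plane, and let $\Gamma$ be an
irreducible lattice in $\PSL_2(\RR)^2$, cocompact or not. The slices
$\HH\times\{w\}$ define an algebraic foliation on the quasi-projective
surface $\Gamma\backslash\HH^2$. Such foliations are called \emph{Hilbert
modular}. We will use the classification of foliations in the following
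form; see \cite{Bru}, Chapter~9, and \cite{McQ2}.

\begin{thm}
\label{thm:class}
{\rm (Brunella, McQuillan, Mendes)}
Let $\calF$ be a reduced foliation on a smooth complex projective surface
$X$, with $K_\calF$ not big. Then one of the following holds.
\begin{enumerate}
\item[a.] $\calF$ has a nonconstant rational first integral.
\item[b.] $\calF$ is Riccati or turbulent. That is, it is transverse to the
general fiber of a fibration of genus zero or one, respectively.
\item[c.] $K_\calF$ has Kodaira dimension zero. In this case $X$ is
rationally dominated by a smooth projective surface that carries a nonzero
global vector field.
\item[d.] $\calF$ is birational to a Hilbert modular foliation.
\end{enumerate}
\end{thm}

In cases (b) and (c), the surface $X$ is not of general type.

\section{Abelian varieties over the multiplicative group}
\label{sect:siegel}

Fix $N\geq3$, prime to $p$ if $p>0$. Let $\calA_{g,N}$ be the moduli space
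of principally polarized abelian varieties of dimension $g$ with full level
$N$ structure.

\begin{thm}
\label{thm:siegel}
Every analytic map $f:\Gm\to\calA_{g,N}$ over $K$ is constant.
\end{thm}

For $p=0$ this is \cite{JV}, Theorem~1.8. For $p>0$, Javanpeykar and
Vezzani proved it for maps with finite $p$-adic monodromy, using Scholze's
perfectoid Siegel space. Oswal, Shankar and Zhu \cite{OSZ} proved it for
maps defined over a discretely valued field. We need it for arbitrary $K$
and arbitrary monodromy. For the rest of this section, assume that $p>0$.

We use three known results. Tate twists are omitted, as $K$ is
algebraically closed.

First, by L\"utkebohmert's Riemann existence theorem \cite{Lut}, finite
\'etale covers of the analytification of a $K$-variety are algebraic. In
particular, the connected finite \'etale covers of $\Gm$ are the maps
$z\mapsto z^n$.

Second, let $\LL$ be the local system of first cohomology, with
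$\ZZ_p$-coefficients, of the universal abelian scheme. On the pro-\'etale
site there is a Hodge--Tate exact sequence
\begin{equation}
\label{eq:HT}
0\longrightarrow\calE'\otimes\Ohat\longrightarrow\LL\otimes\Ohat
\stackrel{q}{\longrightarrow}\calE\otimes\Ohat\longrightarrow0,
\end{equation}
where $\calE'$ and $\calE$ are vector bundles on $\calA_{g,N}$. Let
$\MM_0$ be the kernel of the induced map
$\LL\otimes\BdR\to\calE\otimes\Ohat$, and let $\xi$ generate the kernel of
$\BdR\to\Ohat$. The de Rham comparison theorem shows that $\MM_0$ is
locally free over $\BdR$ and that
\begin{equation}
\label{eq:dR}
\MM_0/\xi\MM_0\cong\calH\otimes\Ohat,
\end{equation}
where the vector bundle $\calH$ is relative de Rham cohomology. See
\cite{Sch1}, Theorems~7.2 and~8.8 and Proposition~7.9, and \cite{CS},
Section~2.2. Both \eqref{eq:HT} and \eqref{eq:dR} are preserved by
pullback along $f$.

Third, at infinite level at $p$, the kernel of $q$ defines the Hodge--Tate
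period map to a flag variety. The flag variety has a finite cover by
affinoids with the following property. The preimage of each of them is also
the preimage of an affinoid in the minimal compactification at some finite
level $p^m$. This is \cite{Sch2}, Theorem~III.3.18.

{\bf Proof of Theorem~\ref{thm:siegel}.}
We are free to replace $f(z)$ by $f(z^n)$. Since
$\operatorname{GL}_{2g}(\ZZ_p)$ has an open pro-$p$ subgroup, we may
assume that $f^*\LL$ becomes trivial after adjoining all $p$-power roots of
$z$. Let $\Lambda\cong\ZZ_p^{2g}$ be its module of sections on that tower,
and let $\gamma$ be a topological generator of the Galois group of the
tower.

Let $V=\{\rho^{-1}\leq|z|\leq\rho\}$, where $\rho\in|K^\times|$ and
$\rho>1$. Put $R=\calO(V)$. Every vector bundle on $V$ is free. The tower
over $V$ is affinoid perfectoid, and its ring $\tilde R$ consists of the
convergent series $\sum_{m\in\ZZ[1/p]}c_mz^m$. The element $\gamma$
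multiplies $z^m$ by a $p$-power root of unity, which equals $1$ only for
$m\in\ZZ$. Hence, for a vector bundle $\calE$ on $V$:
\begin{enumerate}
\item[(i)] every eigenvalue of $\gamma$ on $\calE(V)\otimes_R\tilde R$ is a
$p$-power root of unity;
\item[(ii)] every element of $\calE(V)\otimes_R\tilde R$ killed by a power
of $\gamma-1$ lies in $\calE(V)$, and so is fixed by $\gamma$.
\end{enumerate}

An eigenvector of $\gamma$ in $\Lambda\otimes K$ either has nonzero image
under $q$ or lies in $\calE'(V)\otimes\tilde R$. By (i), its eigenvalue is
a $p$-power root of unity. After one more substitution $z\mapsto z^{p^a}$,
we may therefore assume that $\gamma$ acts on $\Lambda$ as $1+\nu$, with
$\nu$ nilpotent. This condition does not depend on $V$.

By (ii), $q(\Lambda)\subseteq\calE(V)$. Thus $q$ is obtained by extension
of scalars from an $R$-linear map $\Lambda\otimes R\to\calE(V)$, which is
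onto because it is onto at each point. Its kernel $W$ is a direct summand
of $\Lambda\otimes R$. Since $q(\Lambda)$ is fixed by $\gamma$, we have
\begin{equation}
\label{eq:nuW}
\nu\Lambda\subseteq W .
\end{equation}

We claim that $W$ is stable under $D$, acting on the second factor of
$\Lambda\otimes R$. Let $B$ be the value of $\BdR$ on the tower over $V$.
Let $z^\flat\in\tilde R^\flat$ be the system of roots of $z$, and write
$\gamma z^\flat=\epsilon z^\flat$ with $\epsilon\in K^\flat$. We may take
$\xi=[\epsilon]-1$, which is fixed by $\gamma$. Put $M=\Lambda\otimes B$.
The sections of $\MM_0$ on the tower are
$$M_0=\{x\in M:\ x\bmod\xi\in W\otimes_R\tilde R\}.$$
By \eqref{eq:dR}, there is a $\gamma$-equivariant injection
\begin{equation}
\label{eq:inj}
M_0/\xi M_0\hookrightarrow\calH(V)\otimes_R\tilde R .
\end{equation}

For $h=\sum c_nz^n\in R$, choose compatible $p$-power roots $c_n^\flat$ of
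each $c_n$, and set
$$\tilde h=\sum_n[c_n^\flat][z^\flat]^n\in B/\xi^2B .$$
The series converges because $c_n^\flat(z^\flat)^n\to0$ in
$\tilde R^\flat$. It lifts $h$. Since $[\epsilon]^n\equiv1+n\xi$ modulo
$\xi^2$, we have
$$\gamma\tilde h=\tilde h+\xi\,Dh,\qquad(\gamma-1)^2\tilde h=0 .$$
Now let $w=\sum\lambda_i\otimes h_i\in W$, and put
$\tilde w=\sum\lambda_i\otimes\tilde h_i\in M_0/\xi^2M$. Then
\begin{equation}
\label{eq:gw}
(\gamma-1)\tilde w=\nu\tilde w+\xi(1+\nu)Dw,
\end{equation}
and $\tilde w$ is killed by a power of $\gamma-1$. Note that
$\xi^2M\subseteq\xi M_0$. By \eqref{eq:inj} and (ii), the image of
$\tilde w$ in $M_0/\xi M_0$ is fixed by $\gamma$. So the left side of
\eqref{eq:gw} lies in $\xi M_0/\xi^2M=\xi(W\otimes\tilde R)$.

In particular, $\nu\tilde w$ vanishes modulo $\xi$. It also lies in
$\nu\Lambda\otimes B/\xi^2B$, which is a direct summand of $M/\xi^2M$.
Hence it lies in $\xi(\nu\Lambda\otimes\tilde R)$, and so in
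$\xi(W\otimes\tilde R)$ by \eqref{eq:nuW}. Equation \eqref{eq:gw} now shows
that $(1+\nu)Dw\in W$. Using \eqref{eq:nuW} again, $Dw\in W$, as claimed.

The map from $V$ to the Grassmannian defined by $W$ thus has derivative
zero, and so it is constant. Letting $\rho\to\infty$, we see that the
Hodge--Tate period map is constant on the lift of $f$ to infinite level.
By Scholze's theorem, for suitable $m$ and $m'$, a lift of $f(z^{p^{m'}})$
to level $p^m$ takes its values in an affinoid. Bounded analytic functions
on $\Gm$ are constant, and therefore so is $f$.
\qed

\section{Leaves as Berkovich curves}
\label{sect:leaves}

In this section we assume that $K$ is spherically complete and that
$|K^\times|=\RR_{>0}$. A \emph{smooth curve} will mean a smooth Hausdorff
Berkovich space of dimension one, without boundary. All of its points are
of type~I or~II.

Let $\calF$ be a foliation without singularities on a smooth
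quasi-projective surface $S$. A \emph{plaque} is a reduced closed analytic
subspace of pure dimension one, in an open subset of $S$, that is tangent
to $\calF$. There is a unique formal leaf through each $K$-point. Hence
plaques are smooth, and two plaques through a $K$-point have the same germ
there.

Two plaques through any other point $x$ also have the same germ. Indeed,
their intersection is an analytic subspace containing $x$, so it cannot
have dimension zero at $x$. The plaques therefore glue along open subsets
to a smooth curve with a continuous injection into $S$. It is Hausdorff
because $S$ is.

\begin{defin}
The connected components of this curve are the \emph{leaves} of $\calF$.
\end{defin}

\begin{lemma}
\label{lem:leaf}
Let $S$ and $\calF$ be as above.
\begin{enumerate}
\item[a.] Let $C$ be a connected smooth curve. Every nonconstant analytic
map $h:C\to S$ tangent to $\calF$ factors through a leaf.
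\item[b.] If $\pi:S_1\to S$ is finite \'etale, then each leaf of
$\pi^*\calF$ is finite \'etale over a leaf of $\calF$.
\end{enumerate}
\end{lemma}

{\bf Proof.}
The map $h$ has no boundary and has discrete fibers. By \cite{Berk2},
Section~3.1, each point of $C$ has an open neighborhood that is finite over
an open subset of $S$. The image of that neighborhood is a plaque, which
proves (a). Preimages of plaques under $\pi$ are plaques, and so are the
images of small plaques. This proves (b).
\qed

We recall the structure of a connected smooth curve $L$; see \cite{Duc},
Chapter~5. Let $\Delta$ be the set of points of $L$ that have no
neighborhood isomorphic to an open disk.
\begin{itemize}
\item If $\Delta$ is empty, then $L$ is $\PP^1$, $\Aff^1$, or an open disk.
\item Otherwise $\Delta$ is a closed, connected, locally finite graph of
type~II points, and the components of $L\setminus\Delta$ are open disks.
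Each point of $\Delta$ of genus zero has valence at least two.
\item If every point of $\Delta$ has genus zero and valence two, then $L$
is a Tate curve or an annulus $\{r_1<|z|<r_2\}$, with
$0\leq r_1<r_2\leq\infty$.
\end{itemize}

\begin{lemma}
\label{lem:param}
Let $L$ be a connected smooth curve that admits a nonconstant analytic map
$\phi:\Gm\to L$. Then $L$ is $\PP^1$, $\Aff^1$, $\Gm$, or a Tate curve.
\end{lemma}

{\bf Proof.}
By Liouville's theorem, $\phi$ cannot take its values in a disk, or in an
annulus other than $\Gm$. So we may assume that $\Delta$ is nonempty, and
then $J=\phi^{-1}(\Delta)$ is nonempty as well.

Locally $\phi$ is a finite map. Hence $J$ is a closed, locally finite graph
of type~II points. For $x\in J$, every branch at $\phi(x)$ is the image of
a branch at $x$, and $\phi(x)$ has genus zero by L\"uroth's theorem. It
follows that every point of $J$ has valence at least two.

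Let $I\subseteq\Gm$ be the line of Gauss norms $|\cdot|_t$. The components
of $\Gm\setminus I$ are open disks with compact closure. If $J$ met one of
them, then a point of $J$ in that disk farthest from $I$ would have valence
at most one. Thus $J\subseteq I$, and the valence condition forces $J=I$.

Each point of $\phi(I)$ therefore has valence exactly two in $\Delta$, and
$\phi:I\to\Delta$ is a local homeomorphism. It multiplies lengths locally
by positive integers, so its image is closed as well as open. Hence
$\phi(I)=\Delta$, and $L$ is a Tate curve or the annulus $\Gm$.
\qed

\section{Hilbert modular foliations}
\label{sect:hilb}

Any countably many varieties and morphisms over $\CC$ are defined over a
countable algebraically closed field, and such a field embeds in $K$. The
same holds with $\CC$ and $K$ interchanged. Since both fields have
uncountable transcendence degree, the embedding may be prescribed on a
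countable subfield. We use this to transport algebraic data in either
direction. By a Hilbert modular foliation over $K$ we mean one transported
from $\CC$.

Let $\Gamma\subseteq\PSL_2(\RR)^2$ be an irreducible lattice, and put
$S=\Gamma\backslash\HH^2$. By Margulis' arithmeticity theorem \cite{Mar},
$\Gamma$ comes from a quaternion algebra $Q$ over a totally real field $F$,
split at exactly two real places. In particular, $[F:\QQ]\geq2$. The
commensurator of $\Gamma$ in $\PSL_2(\RR)^2$ is the image of the group of
elements of $Q^\times$ with totally positive reduced norm.

Choose a sufficiently small neat normal subgroup $\Gamma'$ of finite index
in $\Gamma$. Put $S'=\Gamma'\backslash\HH^2$ and $G=\Gamma/\Gamma'$. The
Hilbert modular foliation $\calF'$ on the smooth surface $S'$ is
$G$-invariant and has no singularities. We need three further facts.
\begin{enumerate}
\item[(H1)] Only finitely many points of $S'$ have nontrivial stabilizer in
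$G$. Indeed, by irreducibility, a nontrivial element of $\Gamma$ is
nontrivial in both factors, so its fixed points are isolated.
\item[(H2)] There is a nonconstant morphism $S'\to\calA_{g,N}$ for some
$g$, with $N$ as in Section~\ref{sect:siegel}. This holds because
quaternionic Shimura varieties are of abelian type (\cite{Del},
Proposition~2.3.10), together with Borel's algebraicity theorem \cite{Bor}.
\item[(H3)] The surface $S'$ has a smooth compactification whose boundary
is a possibly empty union of cycles of rational curves. These curves are
tangent to $\calF'$. The only singularities of $\calF'$ are the nodes of
the cycles, and they are reduced (\cite{Bru}, Chapter~9). By
\eqref{eq:sep}, a formal arc tangent to $\calF'$ that meets the boundary is
contained in it.
\end{enumerate}

A \emph{correspondence fixing} a point $x_0$ of a smooth variety $Y$ will
mean a pair of finite \'etale maps $p_1,p_2:Y_1\to Y$, with $Y_1$
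connected, and a point $x_1\in Y_1$ such that $p_1(x_1)=p_2(x_1)=x_0$. Its
\emph{derivative} is the automorphism $dp_2\circ dp_1^{-1}$ of $T_{x_0}Y$.

\begin{lemma}
\label{lem:hecke}
Let $x_0\in S'$ have nontrivial stabilizer in $G$. Then there is a
correspondence on $S'$ fixing $x_0$, with $p_1^*\calF'=p_2^*\calF'$, whose
derivative acts on $T_{x_0}\calF'$ by an algebraic number $\lambda$ that
has degree at least four and is not a root of unity.
\end{lemma}

{\bf Proof.}
Lift $x_0$ to $\tilde x_0\in\HH^2$. It is fixed by a nontrivial element of
$\Gamma$, represented by some $\gamma_0\in Q^\times$. This element is
elliptic at the two split places, and $Q$ is definite at the other real
places. So $E=F(\gamma_0)$ is a CM field, of degree $2[F:\QQ]\geq4$.

Every $e\in E^\times$ has totally positive reduced norm and commutes with
$\gamma_0$. Hence it commensurates $\Gamma'$ and fixes $\tilde x_0$. Put
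$$Y_1=(\Gamma'\cap e^{-1}\Gamma'e)\backslash\HH^2 .$$
The identity and $e$ induce two finite \'etale maps $Y_1\to S'$, which are
algebraic by \cite{Bor}. They form a correspondence that fixes $x_0$ and
respects $\calF'$. Its derivative on $T_{x_0}\calF'$ is the image of
$e/\bar e$ under an embedding $E\to\CC$.

The purely imaginary elements of $E$ form an $F$-line, which is not
contained in any proper subfield of $E$. There are finitely many subfields,
so some purely imaginary $\delta$ generates $E$ over $\QQ$. For
$n=1,2,\ldots$, the numbers $(n+\delta)/(n-\delta)$ are distinct, and each
generates $E$. Only finitely many of them are roots of unity. Take
$e=n+\delta$ with $n$ large.
\qed

No such correspondence exists on a hyperbolic affine curve. The use of
Margulis' commensurator theorem to study correspondences on curves goes
back at least to Mochizuki \cite{Moc}.

\begin{lemma}
\label{lem:corr}
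Let $U$ be a smooth connected affine curve over $K$ other than $\Aff^1$ and
$\Gm$. Let $\lambda$ be the derivative of an algebraic correspondence
fixing a point of $U$. Then either $\lambda$ is a root of unity, or
$[\QQ(\lambda):\QQ]\leq2$.
\end{lemma}

{\bf Proof.}
We may transport everything to $\CC$. Then $U=\Lambda\backslash\HH$, where
$\Lambda$ is a lattice that is not cocompact. The correspondence lifts to
an element $h$ of the commensurator of $\Lambda$ that fixes a point of
$\HH$ with derivative $\lambda$.

If $\lambda$ is not a root of unity, then the commensurator is not
discrete. By Margulis' theorem (\cite{Mar}, Chapter~IX), $\Lambda$ is
arithmetic. Since it is not cocompact, after a conjugation it is
commensurable with $\PSL_2(\ZZ)$, and $h\in\PGL_2(\QQ)$. Therefore
$$\lambda+\lambda^{-1}+2=\frac{(\operatorname{tr}h)^2}{\det h}\in\QQ .$$
\qed

\begin{thm}
\label{thm:hilb}
No analytic curve with Zariski dense image is tangent to a foliation that
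is birational to a Hilbert modular foliation.
\end{thm}

{\bf Proof.}
Transport to $K$ all of the data above, including one correspondence from
Lemma~\ref{lem:hecke} for each of the points in (H1). Zariski density is
preserved when $K$ is enlarged, so we may assume that $K$ is as in
Section~\ref{sect:leaves}.

Suppose there is such a curve. It defines an analytic map $f$ from $\Gm$ to
the Baily--Borel compactification of $S$. Pull back the $G$-cover given by
the Baily--Borel compactification of $S'$, and let $C$ be the normalization
of an irreducible component. Then $C$ is a connected smooth curve, and
$C/H=\Gm$, where $H\subseteq G$ is the stabilizer of the component.

The curve $C$ maps analytically to the compactification in (H3). This map
is tangent to $\calF'$ and has Zariski dense image, so by (H3) its image
lies in $S'$. By Lemma~\ref{lem:leaf}.a, it factors through a leaf $\calL$
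of $\calF'$. The leaf is Zariski dense in $S'$ and stable under $H$.
Passing to quotients gives a nonconstant map
$$\Gm\longrightarrow L=\calL/H .$$
By Lemma~\ref{lem:param}, $L$ is an algebraic curve.

The leaf $\calL$ injects into $S'$. By (H1), the finite map $\calL\to L$ is
therefore \'etale outside a finite set. The Riemann existence theorem
\cite{Lut} shows that $\calL$ is also an algebraic curve. It is not
projective, for otherwise its image in $S'$ would be algebraic. Hence
$\calL$ is affine, and $L$ is $\Aff^1$ or $\Gm$.

If $\calL$ is $\Aff^1$ or $\Gm$, then by Theorem~\ref{thm:siegel} it lies
in a fiber of the morphism in (H2). This contradicts Zariski density. So
$\calL$ is neither of these curves. It follows that $\calL\to L$ is
ramified, and so $\calL$ contains a point $x_0$ with nontrivial stabilizer
in $G$.

Let $(p_1,p_2,x_1)$ be the correspondence of Lemma~\ref{lem:hecke} fixing
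$x_0$, and let $\calL_1$ be the leaf of $p_1^*\calF'=p_2^*\calF'$ through
$x_1$. By Lemma~\ref{lem:leaf}.b, both $p_1$ and $p_2$ restrict to finite
\'etale maps from $\calL_1$ onto the leaf through $x_0$, which is $\calL$.

By \cite{Lut}, the curve $\calL_1$ has an algebraic structure for which
$p_1$ is algebraic. The map $p_2$ is proper, so it carries a small
punctured disk around each puncture of $\calL_1$ into a punctured disk
around a puncture of $\calL$. It therefore extends to the smooth
compactifications, and it too is algebraic.

We have obtained an algebraic correspondence on $\calL$ fixing $x_0$. Its
derivative has degree at least four and is not a root of unity. This
contradicts Lemma~\ref{lem:corr}.
\qed

\section{The Degeneracy Theorem}
\label{sect:thm}

We can now say which foliations may carry a Zariski dense analytic curve.

\begin{thm}
\label{thm:main}
Let $\calF$ be a foliation on a smooth projective surface $X$ over $K$.
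Suppose that some analytic curve $f:\Gm\to X$ tangent to $\calF$ has
Zariski dense image. Then a reduced model of $\calF$ is Riccati, turbulent,
or of Kodaira dimension zero. In particular, $X$ is not of general type.
\end{thm}

\begin{remarks}
\hspace{1pt}
\begin{enumerate}
\item[1.] There is no hypothesis on the growth of $f$, on its field of
definition, on the reduction of $X$, or on the residue characteristic.
\item[2.] Each of the three types occurs; see Example~\ref{ex:tate}.
\end{enumerate}
\end{remarks}

{\bf Proof of Theorem~\ref{thm:main}.}
The curve $f$ lifts to every blow-up of $X$, so we may assume that $\calF$
is reduced. By Lemma~\ref{lem:refined}, $K_\calF$ is not big. Transport
$(X,\calF)$ to $\CC$, apply Theorem~\ref{thm:class}, and transport the
conclusion back to $K$. In case (a), the first integral would be constant
along $f$, contradicting density. Case (d) is excluded by
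Theorem~\ref{thm:hilb}. Only cases (b) and (c) remain.
\qed

{\bf Proof of the Main Theorem.}
By the remark following Lemma~\ref{lem:taut}, it suffices to show that $f$
does not have Zariski dense image. Suppose that it does. Then the Zariski
closure of the image of $f':\Gm\to\PP(T_X)$ is a surface that dominates
$X$. Let $Y$ be a resolution of that surface. The map $\pi:Y\to X$ is
generically finite, so $Y$ is of general type.

A general point $y\in Y$ represents a line in $T_{\pi(y)}X$, and $d\pi$
identifies that line with a line in $T_yY$. These lines define a foliation
on $Y$. The lift of $f'$ to $Y$ is tangent to it and has Zariski dense
image, contradicting Theorem~\ref{thm:main}.
\qed

The cotangent bundle of $X$ is called \emph{big} if $\calO(1)$ is big on
$\PP(T_X)$. By \cite{Bog}, this holds for every surface of general type
with $c_1^2>c_2$.

\begin{cor}
\label{cor:big}
Let $X$ be a smooth projective surface of general type over $K$ with big
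cotangent bundle. Then $X$ has finitely many curves of geometric genus at
most one, and every nonconstant analytic curve $\Gm\to X$ lies in one of
them. Every nonconstant entire curve lies in a rational one. If $X$ has no
curves of geometric genus at most one, then $X$ is $K$-analytically Brody
hyperbolic.
\end{cor}

{\bf Proof.}
The finiteness statement is Bogomolov's, and we recall his argument. Let
$Z\subseteq\PP(T_X)$ be the divisor of a nonzero section of
$\calO(m)\otimes A^{-1}$, where $A$ is ample on $X$. This bundle has
negative degree on the tangent lift of any curve of genus at most one, so
that lift lies in $Z$.

The components of $Z$ that do not dominate $X$ account for finitely many
curves. A resolution $Y$ of any other component carries a foliation as
above, and all but finitely many of the lifts lying in that component are
invariant curves. By \cite{Jou}, either there are finitely many invariant
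curves, or they are components of the fibers of a rational map to a curve.
In the second case, only finitely many have genus at most one, because $Y$
is of general type.

Now let $f$ be a nonconstant analytic curve. By Lemma~\ref{lem:taut}, the
image of $f'$ is not Zariski dense in $\PP(T_X)$, so the Main Theorem
applies. An entire curve cannot dominate a curve of genus one, by
\cite{Berk1}, Theorem~4.5.1.

Finally, suppose that $X$ has no curves of genus at most one. An abelian
variety cannot dominate $X$ or a curve of genus at least two, so every map
from an abelian variety to $X$ is constant. By \cite{JV}, Section~2,
hyperbolicity may be tested on abelian varieties and on $\Gm$.
\qed

Surfaces in $\PP^3$ do not have big cotangent bundle. For them, we use the
results of Demailly and El Goul on second-order jets.

\begin{cor}
\label{cor:kob}
Let $X\subseteq\PP^3$ be a surface of degree $d\geq21$ over $K$ whose
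coefficients are algebraically independent over $\QQ$. Then $X$ is
$K$-analytically Brody hyperbolic.
\end{cor}

{\bf Proof.}
Let $X_1=\PP(T_X)$. Let $V_1\subseteq T_{X_1}$ be the rank two bundle of
vectors whose projection to $T_X$ lies in the tautological line. Put
$X_2=\PP(V_1)$ and $D_2=\PP(T_{X_1/X})$. Let $B_2\subseteq X_2$ be the
common zero locus of all sections of the bundles
$\calO_{X_2}(m)\otimes A^{-1}$, for $m\geq1$, where $A$ is ample on $X$.

For a very general complex surface of degree $d\geq21$, it is shown in
\cite{DE} that $B_2\neq X_2$, and that $\calO_{X_2}(1)$ is big on every
irreducible component of $B_2$, other than $D_2$, that dominates $X_1$.
Such a surface also contains no curve of geometric genus at most one
\cite{Xu}. These are algebraic statements, so they hold for $X$.

Let $f$ be a nonconstant analytic curve in $X$. Its lift $f'$ is tangent to
$V_1$, and so it has a further lift $f'':\Gm\to X_2$. By
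Lemma~\ref{lem:taut}, $T_{\calO_{X_2}(1)}\leq O(1)$, whereas
$T_A\to\infty$. Hence $f''$ lies in $B_2$. It does not lie in $D_2$,
because $f$ is nonconstant.

If $f'$ had Zariski dense image, then the closure of the image of $f''$
would be a component of $B_2$ dominating $X_1$. This contradicts
Lemma~\ref{lem:taut}. So the Main Theorem applies, and $f$ lies in a curve
of genus at most one, which is impossible. We conclude as in
Corollary~\ref{cor:big}.
\qed

\section{Examples}
\label{sect:ex}

We first show that the list in Theorem~\ref{thm:main} cannot be shortened,
and that the general type hypothesis in the Main Theorem is needed. For
$0<|q|<1$, let $E_q=\Gm/q^{\ZZ}$ be the Tate curve.

\begin{example}
\label{ex:tate}
The curve $z\mapsto(z,z)$ in $\PP^1\times E_q$ has Zariski dense image. It
is tangent to the foliation generated by the sum of $z\,d/dz$ on the two
factors. This foliation is both Riccati and turbulent.

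Next, let $q_1$ and $q_2$ be multiplicatively independent. The diagonal
homomorphism $\Gm\to E_{q_1}\times E_{q_2}$ is injective. A nonconstant
homomorphism from $\Gm$ to an elliptic curve has infinite kernel, so the
image is Zariski dense. It is tangent to a linear foliation, which has
Kodaira dimension zero. Dividing by $\pm1$ and using the coordinate
$z+z^{-1}$ gives a Zariski dense entire curve, tangent to a foliation, on a
Kummer surface.
\end{example}

The arithmetic arguments of Sections~\ref{sect:siegel}
and~\ref{sect:hilb} are needed even when $c_1^2>c_2$.

\begin{example}
Let $X=\Gamma\backslash\HH^2$, where $\Gamma$ is an irreducible cocompact
lattice without torsion. Then $X$ is of general type and $c_1^2=2c_2$. Its
Hilbert modular foliations satisfy $K_\calF^2=0$ with $K_\calF$ nef, so
Lemma~\ref{lem:refined} gives no contradiction. Jet differentials of higher
order do not help either. Diverio and Rousseau \cite{DR} showed that those
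which vanish on an ample divisor all vanish along these foliations.
\end{example}

In the complex proof of the degeneracy theorem, the normal bundle of the
foliation has a flat connection along the leaves. Away from the
singularities, Stokes' theorem then bounds its degree on a large disk by
the boundary length. Our last example shows that a bounded connection gives
no such bound over $K$.

\begin{example}
\label{ex:theta}
Let $f:\Gm\to E_q$ be the quotient map. Let $L=\calO(3o)$, where $o$ is the
origin, and let $s$ be the canonical section of $L$. If $\theta$ is the
theta function, with simple zeros at the points of $q^{\ZZ}$, then
$e=f^*s/\theta^3$ is a nowhere vanishing section of $f^*L$. Give $f^*L$ the
analytic connection for which $e$ is horizontal.

For any nonzero section $\sigma$ of $L$, the connection form in the frame
$f^*\sigma$ is $(Dg/g)\,dz/z$, where $g=f^*\sigma/e$. By \eqref{eq:logder},
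the coefficient $Dg/g$ has norm at most $1$ on every circle. Meanwhile,
$\|Df\|_t$ is bounded above and below by positive constants. The analogue
of Stokes' theorem would therefore give $T_L(t)=O(t)$. But in fact
$$T_L(t)\geq3\sum_{n\in\ZZ}w_{q^n}(t)-O(1)
=\frac{3t^2}{\log|q|^{-1}}+O(t).$$
\end{example}

On an arbitrary surface of general type, jet differentials force an
analytic curve to satisfy a differential equation, but its order may be
greater than one. The curve is then a leaf of a foliation on a variety of
higher dimension, where no analogue of Theorem~\ref{thm:class} is known.
Whether such a curve can have Zariski dense image when $p>0$ remains an
open question.

\end{document}
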